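# The hereditary approximation property implies superreflexivity

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that every Banach space which is not superreflexive has a subspace without the compact approximation property. In particular, a space all of whose subspaces have the approximation property is reflexive. This answers a question of Johnson and Szankowski.

## Introduction

A Banach space has the approximation property (in short AP) if its identity is a limit of finite rank operators, uniformly on compact sets. Allowing compact operators instead defines the compact approximation property (CAP). A space has the *hereditary* approximation property (HAP) if all its closed subspaces have the AP.

The first non-Hilbertian spaces with the HAP were found by Johnson [J 1]. Pisier [P 1] showed that all weak Hilbert spaces have it, and Johnson and Pisier [JP] showed that in these spaces the ranks of the approximating operators can be taken proportional to the dimension. Johnson and Szankowski [JS 1] later proved the HAP for every space whose $n$-dimensional subspaces move away from $\ell_2^n$ slowly enough. See [J 2] for a survey.

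In the opposite direction, the basic result is Szankowski's theorem ([S]; cf. [LT 2], Theorem 1.g.6). It says that if every subspace of $X$ has the CAP, then

$$X\ \text{ has type } p \text{ and cotype } q \text{ for all } p<2<q. \tag{0.1}$$

Condition (0.1) does not imply reflexivity, as shown by the examples of Pisier and Xu [PX] (see also [Ja 2]). Weak Hilbert spaces are reflexive, but this is a separate theorem of Johnson (cf. [P 2], chapter 14), and the proof in [JP] uses both it and the AP. Johnson and Szankowski [JS 1] asked whether the HAP by itself forces reflexivity.

Recall that $X$ is superreflexive if every space finitely representable in $X$ is reflexive. By [E 1], this holds iff $X$ has an equivalent uniformly convex norm.

**Main Theorem.** *Every real or complex Banach space which is not superreflexive has a subspace which fails the compact approximation property.*

It follows that in a space with the HAP every subspace has the *metric* approximation property. It also follows that Lidskii's trace formula can hold only in superreflexive spaces (§4).

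The proof follows Enflo's scheme [E 2], as developed by Davie [D] and Szankowski [S]. We look for finite dimensional blocks such that every operator has almost the same normalized trace on consecutive blocks. The non-Hilbertian feature we exploit is the logarithmic growth of the triangular projection, which occurs in every non-superreflexive space. It allows us to compare the traces of an operator on positive and on negative frequencies. Since there are equally many of each, this alone does not lead from a block to a larger one.

The new step is to take many copies of this configuration (§1) and to identify frequencies from different copies. The negative frequencies are made to fall into a much smaller set than the positive ones. The identifications come from a matrix over the field with three elements whose rank detects the sign of a frequency (§2). The subspace is assembled in §3.

We write $\mathbb K$ for the scalar field. The letter $C$ denotes constants which depend only on $X$ and may change from line to line.

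## §1. The local structure of non-superreflexive spaces

We begin with a result of Brunel and Sucheston [BS]. A proof is included, since we need it for both scalar fields.

**Lemma 1.1.** *If $X$ is not superreflexive, there is a norm $\|\cdot\|_*$ on the finitely supported scalar sequences, finitely representable in $X$, such that*

(i) *inserting or deleting zero terms does not change the norm;*

(ii) *replacing two adjacent terms by their sum does not increase the norm.*

**Proof:** Take a non-reflexive space which is finitely representable in $X$. By James' theorem [Ja 1], there are vectors $x_i$ in it and functionals $x_j^*$ on it, all of norm at most one, with $x_j^*(x_i)=1/2$ for $j\le i$ and $x_j^*(x_i)=0$ for $j>i$. By Ramsey's theorem we may pass to a subsequence for which

$$\|\mu\|_0=\lim_{n_1\to\infty,\ n_1<n_2<\cdots}\Big\|\sum\mu_ix_{n_i}\Big\|$$

exists for every finitely supported $\mu$. This norm is finitely representable in $X$, satisfies (i), and

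$$\tfrac12\max_j\Big|\sum_{i\ge j}\mu_i\Big|\le\|\mu\|_0\le\sum|\mu_i|. \tag{1.1}$$

Given $\mu=(\mu_1,\dots,\mu_n)$ and positive integers $K_1,\dots,K_n$, replace each $\mu_i$ by a block of $K_i$ terms equal to $\mu_i/K_i$, and take the norm $\|\cdot\|_0$ of the result. By (i) and convexity, this number does not increase when some $K_i$ is replaced by a multiple of itself. Let $\|\mu\|_*$ be its infimum. This is also its limit along $K_1=\dots=K_n=l!$ as $l\to\infty$. Hence $\|\cdot\|_*$ is a norm satisfying (i) and (1.1). The convergence is uniform on bounded subsets of $\mathbb K^n$, so $\|\cdot\|_*$ is finitely representable in $X$.

To check (ii), let $\alpha,\beta$ be adjacent terms and take all the $K_i$ equal to $K$. Put the two corresponding blocks in positions $l$ and $l+1$ of a row of $M+1$ slots of length $K$, and average over $l=1,\dots,M$. Up to an error of $\ell_1$-norm $2|\beta|/M$, the row becomes a constant block of length $MK$ and sum $\alpha+\beta$, followed by zeros. Letting $M\to\infty$ and then taking the infimum over $K$ gives (ii). ∎

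Suppose that a sequence is cut into consecutive pieces, each with sum zero. By (i) and (ii), erasing some of the pieces does not increase its norm. By convexity,

$$\text{multiplying the pieces by scalars of modulus}\le1\text{ increases the norm by a factor}\le4. \tag{1.2}$$

Put $[c]=\|(c_1,-c_1,c_2,-c_2,\dots)\|_*$, and let $\phi(n)=[(1,\dots,1)]$, with $n$ ones. The function $\phi$ is nondecreasing and subadditive.

For $c\in\mathbb K^n$, the average of the translates of $(|c_i|)$ by $0,1,\dots,2n-1$ steps has $n$ terms equal to $\sum|c_i|/2n$. Erasing the other terms and using (1.2), we get

$$\phi(n)\sum|c_i|\le8n[c]. \tag{1.3}$$

**Lemma 1.2.** *Assume also that $X$ satisfies (0.1). Given integers $1\le m\le M$, there are an integer $K\ge1$ and a number $\kappa>0$ such that*

$$\phi(Kn)\le\kappa\sqrt n\quad(1\le n\le M),\qquad \phi(Km)\ge\kappa\sqrt m/4 .$$

**Proof:** Let $\psi(n)=\phi(n)/\sqrt n$. By (0.1) and (1.2), $\log\psi(n)=o(\log n)$.

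We claim that there is $n^*\ge M$ such that $\psi(n)\le2\psi(n^*)$ whenever $n^*/2M\le n\le 2Mn^*$. Otherwise, starting from $n_0=(2M)^{2l}$ and making $l$ moves, we would reach an integer $n_l$ between $(2M)^l$ and $(2M)^{3l}$ with $\psi(n_l)\ge2^l\psi(n_0)$. This is impossible for large $l$.

Take $K=\lfloor n^*/m\rfloor$ and $\kappa=2\psi(n^*)\sqrt K$. The first inequality follows from the claim. Since $n^*/2\le Km\le n^*$, we also have $\phi(Km)\ge\phi(n^*)/2\ge\kappa\sqrt m/4$. ∎

Let $O$ be a finite set and $I$ a finite totally ordered set. We call the sets $\{\omega\}\times I$ the *rows* of $O\times I$. Let $\mathcal M$ be the space of complex functions on $O\times I$ whose sum along each row is zero. A *bump* is a function carried by an interval of a row and having sum zero; its *mass* is its $\ell_1$-norm. For $\mu\in\mathcal M$ put

$$F\mu(\omega,u)=\sum_{s<u}\mu(\omega,s)-\sum_{s>u}\mu(\omega,s).$$

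**Proposition 1.3.** *Suppose that $X$ is not superreflexive and satisfies (0.1). There is a constant $C$ with the following property. For every finite codimensional $X_0\subset X$, all $O$ and $I$, and every $1\le m\le|O|$, there is a $\mathbb K$-linear map $\Phi:\mathcal M\to X_0$ such that:*

(a) *if $\mu$ is a sum of at most $n$ bumps of mass at most $h$, carried by disjoint intervals, then $\|\Phi\mu\|\le Ch\sqrt n$;*

(b) *if $\mu_1,\dots,\mu_L\in\mathcal M$ are carried by disjoint sets of rows, then $\|\Phi(\sum\mu_j)\|\le CL^{2/3}\max_j\|\Phi\mu_j\|$;*

(c) *if $\omega_1,\dots,\omega_m\in O$ are distinct and $u_1,\dots,u_m\in I$, then $\sum_p|F\mu(\omega_p,u_p)|\le C\sqrt m\,\|\Phi\mu\|$ for all $\mu\in\mathcal M$.*

**Proof:** It suffices to treat $\mathbb K$-valued functions. Indeed, if $\mathbb K=\mathbb R$, we can then double the set $O$ and apply the result to $(\operatorname{Re}\mu,\operatorname{Im}\mu)$.

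Apply the two lemmas to $X_0$, with $M=|O||I|$. Write $\mu$ as a finite sequence by listing its rows one after another, and define

$$|||\mu|||=\kappa^{-1}\|(\mu,\mu,\dots,\mu)\|_*\qquad(K\text{ repetitions}).$$

By finite representability there is $\Phi$ with $|||\mu|||\le\|\Phi\mu\|\le2|||\mu|||$. So it is enough to prove the three estimates for $|||\cdot|||$.

A bump carried by an interval with last point $s'$ equals $\sum_s\mu(s)(\delta_s-\delta_{s'})$. Thus a function as in (a) is a convex combination of sums $\sum_p b_p(\delta_{s_p}-\delta_{s'_p})$ with $|b_p|\le h$, having one term in each interval. If there are $n$ intervals, then (1.2) gives $|||\mu|||\le4h\phi(Kn)/\kappa\le4h\sqrt n$.

For (b), (1.2) gives $|||\sum\mu_j|||\le4\operatorname{Average}_\pm|||\sum\pm\mu_j|||$. Now use the type $3/2$ constant of $X$.

For (c), let $v_p$ be the sum of $\mu$ over some initial segment of the row $\omega_p$, and list the $v_p$ in the order of the rows. Erase the other rows and merge the terms of row $\omega_p$ into the pair $(v_p,-v_p)$. This gives $[(v,\dots,v)]\le\kappa|||\mu|||$. By (1.3), applied with $Km$ terms,

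$$\sum_p|v_p|\le\frac{8m\kappa}{\phi(Km)}|||\mu|||\le32\sqrt m\,|||\mu|||.$$

Since the rows have sum zero, $F\mu(\omega,u)=\sum_{s<u}\mu(\omega,s)+\sum_{s\le u}\mu(\omega,s)$. So (c) follows. ∎

## §2. Detecting a sign by a rank

Let $\mathbb F$ be the field with three elements. For $k\in\mathbb F^L\setminus\{0\}$, let $j(k)$ be the index of the last nonzero coordinate of $k$. Let $\epsilon(k)=\pm1$ be that coordinate, regarded as an integer, and put

$$\theta(k)=3^{1-j(k)}\epsilon(k).$$

There are $3^{j-1}$ vectors with prescribed $j(k)=j$ and prescribed sign. In particular $\sum_{k\ne0}\theta(k)=0$.

The aim of this section is the following statement. It is essential that both $R/r$ and $\log r$ can be taken much smaller than $L$.

**Proposition 2.1.** *Let $B$ be a sufficiently large integer, let $L=B^6$, and let $r$ be a power of $3$ with $\log_3r\ge B\log B$. There are an integer $R\le r(\log B)^{13}$ and an injective affine map $A$ from $\mathbb F^L$ to the $R\times R$ matrices over $\mathbb F$ such that every $A(k)$ has rank $R$ or $R-r$, and*

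$$\alpha:=\sum_{k\ne0,\ A(k)\ \text{invertible}}\theta(k)\ \ge\ L/2 . \tag{2.1}$$

We first approximate $\epsilon(k)$ by a polynomial of low degree, as in the method of Razborov and Smolensky [R], [Sm]. We then evaluate this polynomial by commutators. This step is related to [BC], and to the use of Clifford algebras in matrix factorizations [BEH].

Say that a square matrix valued function on $\mathbb F^n$ has *length at most $s$* if it is given by a formula, made of additions and multiplications, with at most $s$ occurrences of affine matrix valued functions. Changing the sign or tensoring with an identity matrix does not increase the length. We write $I_d$ for the identity matrix of order $d$.

**Lemma 2.2.** *Let $q=2^e$. For $1\le a\le B$, let $\ell_{a,1},\dots,\ell_{a,q-1}$ be affine scalar functions and let $M_a$ be an affine matrix valued function. Then*

$$\Big(\sum_a\ell_{a,1}\cdots\ell_{a,q-1}M_a\Big)\otimes I_{3^{eB}}$$

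*has length at most $q^2$.*

**Proof:** This is clear for $e=0$, and we use induction. The algebra $\mathbb F[\xi_1,\dots,\xi_B]/(\xi_1^3,\dots,\xi_B^3)$ has dimension $3^B$. Since the characteristic is $3$, the partial derivatives $\partial_a$ are well defined on it. Together with the multiplication operators $\xi_b$, they satisfy $\partial_a\xi_b-\xi_b\partial_a=\delta_{ab}I$.

Let $p_a'$ be the product of the first $q/2$ functions $\ell_{a,i}$, and let $p''_a$ be the product of the other $q/2-1$. Put

$$G'=\sum_ap_a'\,I\otimes\partial_a,\qquad G''=\sum_ap''_a\,M_a\otimes\xi_a .$$

Then $G'G''-G''G'=(\sum_ap'_ap''_aM_a)\otimes I_{3^B}$. The induction hypothesis applies to $G''$. It applies also to $G'$, once one scalar factor is absorbed in the matrix. So after tensoring with $I_{3^{(e-1)B}}$, both have length at most $q^2/4$, and their commutator has length at most $q^2$. ∎

The next lemma is the standard linearization of a formula (cf. [V]).

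**Lemma 2.3.** *If $G$ has order $r$ and length at most $s$, there is an affine matrix valued function $A$ of order at most $(2s+1)r$ such that $\dim\ker A(k)=\dim\ker G(k)$ for all $k$.*

**Proof:** We can write $G=u(I-N)^{-1}v$, where $u,v$ are constant and $N$ is affine, strictly upper triangular, and of order at most $2sr$. This is proved by induction on the formula.

For affine $G$, take $N=\begin{pmatrix}0&G\\0&0\end{pmatrix}$, $u=(I,0)$ and $v=\binom0I$. For a sum, take $N_1\oplus N_2$, $(u_1,u_2)$ and $\binom{v_1}{v_2}$. For a product, take

$$N=\begin{pmatrix}N_1&v_1u_2\\0&N_2\end{pmatrix},\qquad u=(u_1,0),\qquad v=\binom0{v_2}.$$

Now let $A=\begin{pmatrix}I-N&v\\u&0\end{pmatrix}$. The block $I-N$ is invertible and its Schur complement is $-G$. ∎

**Proof of Proposition 2.1:** Let $q=2^e$ be the least power of $2$ such that $w=q/2-1$ satisfies $3^w\ge24B$. Thus $q=O(\log B)$.

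Cut a vector $y\in\mathbb F^{Bn}$ into consecutive blocks $y^1,\dots,y^B\in\mathbb F^n$, and define

$$\sigma_a(y)=\prod_{i=1}^w(1-y_{an+i})(1+y_{an+i}),\qquad \Sigma y=\sum_{a=1}^B\sigma_a(y)\,y^a\in\mathbb F^n .$$

Here coordinates past the end of $y$ are taken to be zero. Thus $\sigma_a(y)$ is $1$ if the $w$ coordinates following block $a$ vanish, and is $0$ otherwise. Let $P:\mathbb F^L\to\mathbb F$ be the composition of six maps $\Sigma$.

Choose $y$ uniformly among the vectors with a given last nonzero index $j$ and a given sign, and let $a^*$ be the block containing $j$. We have $y^a=0$ for $a>a^*$, and $\sigma_{a^*}(y)=1$. For $a<a^*$, the coordinates tested by $\sigma_a$ either include $y_j$, or are $w$ independent uniform elements of $\mathbb F$. Hence $\Sigma y=y^{a^*}$ with probability at least $1-B3^{-w}$.

The block $y^{a^*}$ has a distribution of the same kind, with the same sign. Applying this six times, we see that for each given $j(k)$ and $\epsilon(k)$,

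$$\operatorname{Prob}\big(P(k)=k_{j(k)}\big)\ge1-6B3^{-w}\ge3/4 .$$

It follows that each value of $j$ contributes at least $3/4-1/4$ to the sum of $\theta(k)$ over $\{k\ne0:P(k)\ne-1\}$. So this sum is at least $L/2$.

Next, let $M=M_0+M_1$ be an affine matrix valued function, with $M_0$ constant and $M_1$ linear. Then $M(\Sigma y)=M_0+\sum_a\sigma_a(y)M_1(y^a)$. By Lemma 2.2, $M(\Sigma y)\otimes I_{3^{eB}}$ has length at most $q^2+1$. Therefore the substitution $G\mapsto(G\circ\Sigma)\otimes I_{3^{eB}}$ multiplies lengths by at most $q^2+1$.

Apply this substitution six times, starting from the function $1+y$ on $\mathbb F$. For large $B$ the integer $3^{6eB}$ divides $r$, so $(1+P(k))I_r$ has length at most $s=(q^2+1)^6$. Lemma 2.3 gives an affine function which is invertible when $P(k)\ne-1$, and has nullity $r$ otherwise.

To make it injective, take its direct sum with the matrix obtained from $I_{L+1}$ by replacing the first row with $(1,k_1,\dots,k_L)$. The resulting order is at most $(2s+2)r$, and $2s+2\le(\log B)^{13}$ for large $B$. ∎

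Let $\Lambda^+$ and $\Lambda^-$ be the sets of $R\times R$ matrices of rank $R$ and $R-r$, respectively. Since $\prod_{i\ge1}(1-3^{-i})>1/2$, we have $|\Lambda^+|\ge3^{R^2}/2$, and there are at most $2\cdot3^{r(R-r)}$ subspaces of dimension $r$ in $\mathbb F^R$. Each such subspace is annihilated by $3^{R(R-r)}$ matrices. Hence

$$|\Lambda^\pm|\le3^{R^2},\qquad |\Lambda^+|/|\Lambda^-|\ge3^{r^2}/4 . \tag{2.2}$$

## §3. Construction of the subspace

By Szankowski's theorem, we may assume from now on that $X$ is not superreflexive and satisfies (0.1).

Fix $A$ as in Proposition 2.1 and an integer $t\ge1$. Let $H^\pm$ be the complex Hilbert space $\ell_2(\{1,\dots,t\}\times\Lambda^\pm)$, with norm $|\cdot|$, and put $H=H^-\oplus H^+$. We regard these as vector spaces over $\mathbb K$.

We call the sets $\{\tau\}\times\Lambda^\pm$ the *sheets*. A vector in $H^+$ or in $H^-$ is *thin* if its nonzero coordinates have the same modulus and lie in different sheets.

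Let $\zeta=e^{2\pi i/3}$, and write $x\cdot\lambda$ for the sum of the entrywise products of two vectors or matrices over $\mathbb F$. An index $\tau$, an $R\times R$ matrix $x$ and a number $\eta\in\{1,i\}$ define a *test pair* of unit vectors $g^\pm\in H^\pm$ by

$$g^\pm(\tau,\lambda)=\eta\,|\Lambda^\pm|^{-1/2}\zeta^{x\cdot\lambda},$$

the coordinates on the other sheets being zero.

**Proposition 3.1.** *For every finite codimensional $X_0\subset X$ there is a $\mathbb K$-linear map $J:H\to X_0$ such that*

$$\|Jc\|\le CL^{2/3}|c|\quad\text{for every thin } c, \tag{3.1}$$

*and, for every test pair,*

$$\|J(g^++g^-)\|\le C, \tag{3.2}$$

$$|\langle c,g^+-g^-\rangle|\le CL^{-1}\|Jc\|\quad\text{for all }c\in H. \tag{3.3}$$

*The constant does not depend on $A$, $t$ or $X_0$.*

**Proof:** Order $I=\mathbb F^L$ lexicographically, with $0<1<2$ and with the first coordinate most significant. Let $\Omega=\Lambda^+\times\Lambda^+\times\mathbb F^L$, $m=|\Omega|$ and $O=\{1,\dots,t\}\times\Omega$. Take $\Phi$ from Proposition 1.3.

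For $\omega=(U,V,z)\in\Omega$, put $\lambda_\omega(k)=UA(k)V$. This is an injective affine function of $k$. For fixed $k$ and uniformly distributed $(U,V)$, it is uniformly distributed on that one of the sets $\Lambda^\pm$ which contains $A(k)$.

For $c\in H$ and $\lambda\in\Lambda^\pm$, write $\tilde c(\tau,\lambda)=|\Lambda^\pm|^{1/2}c(\tau,\lambda)$. Define $Jc=\Phi\mu_c$, where

$$\mu_c\big((\tau,\omega),s\big)=m^{-1/2}\,3^{-L}\sum_{k\ne0}\tilde c\big(\tau,\lambda_\omega(k)\big)\,\zeta^{k\cdot(z-s)} .$$

Every row of $\mu_c$ has sum zero.

*Proof of (3.1).* Suppose that $c\in H^\pm$ is thin, with $d$ nonzero coordinates of modulus $h$. In each row at most one $k$ contributes to the sum. Let $\mu_j$ be the part of $\mu_c$ on the rows where this $k$ has $j(k)=j$. The number of these rows is at most $2\cdot3^{j-1}dm/|\Lambda^\pm|$.

In such a row, fixing $s_1,\dots,s_{j-1}$ defines an interval on which $\mu_c$ has sum zero. So the row consists of $3^{j-1}$ bumps, each of mass $3^{1-j}h(|\Lambda^\pm|/m)^{1/2}$. Proposition 1.3(a) gives $\|\Phi\mu_j\|\le Ch\sqrt{2d}=C\sqrt2\,|c|$. Now apply Proposition 1.3(b).

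*Proof of (3.2).* Fix a test pair. Since $\lambda_\omega$ is affine,

$$x\cdot\lambda_\omega(k)=y_0+k\cdot y,$$

where $y_0\in\mathbb F$ and $y\in\mathbb F^L$ depend only on $x,U,V$. For $c=g^++g^-$, the row $(\tau,\omega)$ of $\mu_c$ is therefore

$$\eta\,m^{-1/2}\zeta^{y_0}\big(\delta_{y+z}-3^{-L}\mathbf 1\big).$$

The rows belonging to other values of $\tau$ vanish. We have $m$ bumps of mass at most $2m^{-1/2}$, and Proposition 1.3(a) applies.

*Proof of (3.3).* We may take $\eta=1$. Let $\operatorname{sgn}(u,s)$ be $1$, $0$ or $-1$ according as $s<u$, $s=u$ or $s>u$. We first claim that, for $k\ne0$,

$$\operatorname{Average}_{u,s\in I}\ \operatorname{sgn}(u,s)\,\zeta^{k\cdot(u-s)}=\frac{i\sqrt3}{9}\,\theta(k). \tag{3.4}$$

Split the average according to the first index $l$ at which $u$ and $s$ differ. If $l<j(k)$, averaging over the coordinate $j(k)$ gives zero. If $l>j(k)$, averaging over the coordinate $l$ gives zero. For $l=j(k)$, with $\epsilon=\epsilon(k)$, we get

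$$3^{1-l}\cdot\tfrac19\big[2(\zeta^{\epsilon}-\zeta^{-\epsilon})+(\zeta^{2\epsilon}-\zeta^{-2\epsilon})\big]=3^{1-l}\cdot\tfrac19\,i\sqrt3\,\epsilon .$$

This proves (3.4).

Now let $c\in H$, and consider

$$W=m^{-1/2}\sum_{\omega\in\Omega}\zeta^{-y_0}\,F\mu_c\big((\tau,\omega),\,y+z\big).$$

By Proposition 1.3(c), $|W|\le C\|Jc\|$. To compute $W$, first average over $z$ with $U,V$ fixed, putting $u=y+z$. By (3.4),

$$W=\frac{i\sqrt3}9\sum_{k\ne0}\theta(k)\ \operatorname{Average}_{U,V}\ \tilde c\big(\tau,\lambda_\omega(k)\big)\,\zeta^{-x\cdot\lambda_\omega(k)} .$$

The last average equals $\langle c,g^\pm\rangle$ when $A(k)\in\Lambda^\pm$. Since $\sum\theta(k)=0$, we obtain

$$W=\frac{i\sqrt3}{9}\,\alpha\,\langle c,g^+-g^-\rangle .$$

Thus (3.3) follows from (2.1). ∎

Write $(\cdot|\cdot)$ for the inner product if $\mathbb K=\mathbb C$, and for its real part if $\mathbb K=\mathbb R$. Let $\overline{\operatorname{tr}}$ denote the trace divided by the dimension, both taken over $\mathbb K$.

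The sets $\Lambda^+$ and $\Lambda^-$ are disjoint. So the orthogonality of characters shows that the average of $(c\,|\,g^+-g^-)(g^++g^-)$ over all test pairs is

$$\frac{c^+}{\dim_{\mathbb K}H^+}-\frac{c^-}{\dim_{\mathbb K}H^-}.$$

(In the real case, the average over $\eta$ supplies the factor $1/2$.) Consequently, if $S$ is a $\mathbb K$-linear operator on $H$ with diagonal blocks $S^\pm$, then

$$\operatorname{Average}\ \big(S(g^++g^-)\,\big|\,g^+-g^-\big)=\overline{\operatorname{tr}}\,S^+-\overline{\operatorname{tr}}\,S^- . \tag{3.5}$$

**Proof of the Main Theorem:** We first fix the parameters. For $n\ge n_0$, with $n_0$ large, apply Proposition 2.1 with

$$B_n=\lfloor n^{2/3}\rfloor,\qquad L_n=B_n^6,\qquad r_n=3^{\lfloor n^{3/4}\rfloor}.$$

Let $\Lambda_n^\pm$ be the resulting sets of matrices. Put $a_n=|\Lambda_n^-|$, $b_n=|\Lambda^+_n|$ and $\rho_n=r_n(\log n)^{13}$. By (2.2), $a_n,b_n\le3^{\rho_n^2}$. Starting from a large integer $t_{n_0}$, define

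$$N_n=t_nb_n,\qquad t_{n+1}=\lfloor N_n/a_{n+1}\rfloor .$$

We claim that $t_{n_0}$ can be chosen so that

$$t_n\ge a_{n+1}\quad\text{for all }n\ge n_0. \tag{3.6}$$

If (3.6) holds for some $n$, then (2.2) gives $N_{n+1}\ge N_n3^{r_{n+1}^2}/8\ge N_n3^{r_{n+1}^2/2}$. Also, (3.6) holds for $n$ as soon as $\log_3N_n\ge2\rho_{n+1}^2$. By induction it therefore suffices to have

$$\log_3t_{n_0}+\tfrac12\sum_{n_0<l\le n}r_l^2\ \ge\ 2\rho_{n+1}^2\quad\text{for all }n\ge n_0 .$$

For large $n$, the last $\lfloor n^{1/4}\rfloor$ terms of the sum are each at least $r_{n+1}^2/9$, and the inequality follows. The finitely many remaining values of $n$ are covered by the choice of $t_{n_0}$.

Let $H_n^\pm$ be the spaces associated with $\Lambda_n^\pm$ and $t_n$. We identify $H_{n+1}^-$ with a coordinate subspace of $H_n^+$ by means of transversal partitions, an idea taken from [S]. List the $N_n$ points of $\{1,\dots,t_n\}\times\Lambda_n^+$ with the first coordinate varying fastest. Cut the first $t_{n+1}a_{n+1}$ points into consecutive runs of length $a_{n+1}$, and identify these runs with the sheets of $H_{n+1}^-$. By (3.6),

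$$\text{a sheet of }H_n^+\text{ and a sheet of }H^-_{n+1}\text{ have at most one point in common.} \tag{3.7}$$

Let $Q_n:H_n^+\to H^-_{n+1}$ be the coordinate projection. The proportion of coordinates that it discards is less than $a_{n+1}/N_n\le1/b_n$.

Next choose $\mathbb K$-linear maps $J_{n_0},D_{n_0},J_{n_0+1},D_{n_0+1},\dots$ into $X$, in this order. The map $J_n$ is defined on $H_n^-\oplus H_n^+$ and is given by Proposition 3.1. The map $D_n$ is defined on $H_n^+$, is given by Dvoretzky's theorem, and satisfies

$$L_n^{2/3}|c|\le\|D_nc\|\le2L_n^{2/3}|c| .$$

After each choice, fix finitely many functionals of norm one which $2$-norm the sum of the ranges chosen so far, and take all later ranges in their common kernel. The ranges then form a Schauder decomposition of their closed span, and its coordinate projections have norm at most $4$.

For $c\in H_n^+$ define

$$\iota_nc=J_n(0,c)+D_nc+J_{n+1}(Q_nc,0).$$

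Let $Y$ be the closed span of the spaces $\iota_n(H_n^+)$, $n\ge n_0$. We show that $Y$ fails the CAP.

Let $\pi_n:Y\to H_n^+$ be the projection onto the range of $D_n$, followed by $D_n^{-1}$. Then $\pi_n\iota_n$ is the identity, $\pi_n\iota_l=0$ for $l\ne n$, and $\|\pi_n\|\le4L_n^{-2/3}$. For $n>n_0$, the component of $y\in Y$ in the range of $J_n$ is

$$J_n(Q_{n-1}\pi_{n-1}y,\ \pi_ny). \tag{3.8}$$

For an operator $T$ on $Y$, put

$$\beta_n(T)=\overline{\operatorname{tr}}\,(\pi_nT\iota_n),\qquad \beta'_n(T)=\overline{\operatorname{tr}}\,\big(Q_n\pi_nT\iota_n|_{H_{n+1}^-}\big).$$

Say that a functional has *cost at most $\delta$* if it has the form $T\mapsto\sum y_l^*(Ty_l)$, with $y_l\in Y$, $y^*_l\in Y^*$ and $\sum\|y_l^*\|\|y_l\|\le\delta$.

The natural orthonormal basis of $H_n^+$ over $\mathbb K$ consists of thin vectors $e$. By (3.1) and the boundedness of $L_{n+1}/L_n$, they satisfy

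$$\|\pi_n\|\,\|\iota_ne\|\le C. \tag{3.9}$$

Both $\beta_n(T)$ and $\beta_n'(T)$ are averages of the numbers $(\pi_nT\iota_ne\,|\,e)$, and the second omits a proportion less than $1/b_n$ of them. Hence $\beta_n$ has finite cost, and $\beta_n-\beta_n'$ has cost at most $C/b_n$.

Now let $n>n_0$, and let $g^\pm\in H_n^\pm$ be a test pair. Define $y_g\in Y$ and $y_g^*\in Y^*$ by

$$y_g=\iota_{n-1}g^-+\iota_ng^+,\qquad y^*_g(y)=\big((Q_{n-1}\pi_{n-1}y,\pi_ny)\,\big|\,g^+-g^-\big).$$

By (3.5),

$$\beta_n(T)-\beta'_{n-1}(T)=\operatorname{Average}\ y_g^*(Ty_g).$$

By (3.3) and (3.8), $\|y_g^*\|\le C/L_n$. On the other hand,

$$y_g=J_{n-1}(0,g^-)+D_{n-1}g^-+J_n(g^-,g^+)+D_ng^++J_{n+1}(Q_ng^+,0).$$

By (3.7), $g^-$ is thin as a vector of $H_{n-1}^+$, and $Q_ng^+$ is thin as a vector of $H_{n+1}^-$. So (3.1) and (3.2) give $\|y_g\|\le CL_n^{2/3}$. Thus $\beta_n-\beta'_{n-1}$ has cost at most $CL_n^{-1/3}\le Cn^{-4/3}$.

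All these costs are summable. Therefore $\beta(T)=\lim_n\beta_n(T)$ exists and has finite cost. In particular, $\beta$ is continuous for the topology of uniform convergence on compact sets ([LT 1], Proposition 1.e.3). Clearly $\beta(I)=1$.

Finally, let $T$ be compact and let $\delta>0$. For some $n_1$, the image under $T$ of the unit ball of $Y$ lies within $\delta$ of $\sum_{l\le n_1}\iota_l(H_l^+)$. For $n>n_1$ the map $\pi_n$ vanishes on this subspace, so $\|\pi_nT\|\le\delta\|\pi_n\|$. By (3.9), $|\beta_n(T)|\le C\delta$. Hence $\beta(T)=0$.

Thus $\beta$ separates the identity from the compact operators, and $Y$ fails the CAP. ∎

## §4. Related results and concluding remarks

In general the AP does not imply the bounded approximation property. For the hereditary versions of these properties the distinction disappears.

**Corollary 4.1.** *If $X$ has the HAP, then $X$ has an equivalent uniformly convex norm, and every subspace of $X$ has the metric approximation property in every equivalent norm.*

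**Proof:** The first assertion follows from the Main Theorem and [E 1]. For the second, use Grothendieck's theorem [G] that a reflexive space with the AP has the metric approximation property. ∎

In particular, a space all of whose separable subspaces have bases is superreflexive. Since subspaces of weak Hilbert spaces are weak Hilbert spaces, the Main Theorem also shows that Johnson's reflexivity theorem for these spaces is a formal consequence of their AP.

Lidskii's formula says that the trace of a nuclear operator with summable eigenvalues is the sum of those eigenvalues. It holds in weak Hilbert spaces [P 1] and in the spaces considered in [JS 2]. The link with the HAP used in the next proof is well known (cf. [JS 2]).

**Corollary 4.2.** *If $X$ has the AP and is not superreflexive, there is a nuclear operator $u$ on $X$ with $u^2=0$ and $\operatorname{tr}u=1$.*

**Proof:** Let $Y\subset X$ fail the AP. By Grothendieck's criterion ([LT 1], Theorem 1.e.4), there are $y_l\in Y$ and $y_l^*\in Y^*$ with

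$$\sum\|y_l^*\|\|y_l\|<\infty,\qquad \sum y_l^*(y_l)=1,\qquad \sum y_l^*(y)y_l=0\quad(y\in Y).$$

Extend the $y_l^*$ to $X$ without increasing their norms, and let $u=\sum y_l^*\otimes y_l$. This operator has trace one, maps $X$ into $Y$, and vanishes on $Y$. ∎

We end with two questions. By (0.1) and the Main Theorem, a space with the HAP is superreflexive and has almost the best possible type and cotype. Our argument does not give the corresponding power types for its moduli. It uses non-reflexivity in an essential way to produce the many copies in Proposition 1.3.

**Problem 4.3.** *If $X$ has the HAP and $q>2$, does $X$ have an equivalent norm with modulus of convexity of power type $q$?*

For weak Hilbert spaces, the approximation of the identity is uniform, with proportional ranks [JP]. We do not know whether any uniformity survives under the HAP alone.

**Problem 4.4.** *Does every space with the HAP have the uniform approximation property?*
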